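\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cost}{\operatorname{cost}}

\title{A proof of the block sets conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the block sets conjecture of Leader, Russell and Walters for every template. The block size can be chosen independently of the number of colours, as conjectured by Ivan, Leader and Walters. We also show that, for every prime $p$, every subtransitive Euclidean set embeds in a set of almost the same circumradius on which a $p$-group acts transitively. With a theorem of P\'alv\"olgyi, this shows that every subtransitive set is Ramsey on spheres of any radius larger than its circumradius.
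\end{abstract}

\section{Introduction}

Let $A$ be a finite alphabet. An \emph{$\ell$-variable word} is a word $w$ over $A\cup\{x_1,\dots,x_\ell\}$ in which every variable occurs. It is \emph{uniform of degree $d$} if every variable occurs exactly $d$ times. Its \emph{pattern} is the sequence of variables left when the letters of $A$ are deleted. For $t\in A^\ell$, let $w(t)$ be the word obtained by substituting $t_i$ for each $x_i$. A \emph{block set} of degree $d$ with \emph{template} $T\in A^\ell$ is a set
\[
\{w(t): t\text{ is a rearrangement of }T\},
\]
where $w$ is uniform of degree $d$.

The \emph{block sets conjecture} of Leader, Russell and Walters \cite{LRW} states that for every $T$ and $r$ there are $d$ and $n$ such that every $r$-colouring of $A^n$ contains a monochromatic block set of degree $d$ with template $T$. Here $d$ is fixed before the colouring is given, which is why the Hales--Jewett theorem does not suffice. Ivan, Leader and Walters \cite[Conjecture 4]{ILW} made the stronger conjecture that $d$ need not depend on $r$.

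The conjecture comes from Euclidean Ramsey theory. A finite Euclidean set is \emph{Ramsey} if, for every $r$, every $r$-colouring of a Euclidean space of high enough dimension contains a monochromatic congruent copy of it. A finite set is \emph{transitive} if a group of isometries acts transitively on it. A set is \emph{subtransitive} if it is congruent to a subset of a finite transitive set, and \emph{subsoluble} if the group can moreover be taken soluble. The block sets conjecture implies that subtransitive sets are Ramsey.

\subsection*{Previous results}

Leader, Russell and Walters \cite{LRW} proved their conjecture for the templates $1\,2^a3^b$, with $d$ depending on $r$. Work of K\v r\'\i\v z \cite{Kriz} and of Kanellopoulos and Karamanlis \cite{KK} gives it, with $d$ independent of $r$, when a soluble subgroup of $S_\ell$ is transitive on the rearrangements of $T$. This covers $1234$. Ivan, Leader and Walters showed that $d=2$ suffices for $123$ and that no single $d$ works for all templates \cite{ILW}. They also settled $1223333$ \cite{Prisms}. Proofs for $112233$ and $12345$ appear in an AI-generated appendix to \cite{Pal}, which its author has not verified. To my knowledge, both conjectures were open in general.

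On the geometric side, a recent preprint of OpenAI \cite{OAI} classifies the Ramsey sets and deduces that all subtransitive sets are Ramsey. P\'alv\"olgyi \cite{Hept} has announced another proof of this last fact, found by ChatGPT and using elementary group theory. I have not seen that proof and cannot compare methods. The fact is reproved below but is not claimed as new. The Ramsey property alone is not known to give block sets; see \cite[Section 3]{Prisms}.

Behague \cite{Beh} showed that nearly all the Ramsey sets then known are subsoluble, and asked whether the $120$-cell and $600$-cell are. P\'alv\"olgyi \cite{Pal} proved that a set with a soluble transitive group is Ramsey on spheres of any radius larger than its circumradius. For simplices this conclusion is due to Matou\v sek and R\"odl \cite{MR}, and the appendix of \cite{Pal} claims it for regular polytopes. P\'alv\"olgyi asked whether every subtransitive (or subsoluble) set lies in a transitive (or soluble transitive) set of only slightly larger circumradius.

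\subsection*{New results}

\begin{theorem}\label{main}
Let $\Omega\subseteq A^\ell$ be a union of $s\ge1$ rearrangement classes. There is a positive integer
\[
d\le 2^{(s\,\ell!)^{\ell-1}}
\]
with the following property. For every $r$ and all sufficiently large $n$, every $r$-colouring of $A^n$ admits a uniform $\ell$-variable word $w$ of length $n$ and degree $d$ such that the colour of $w(t)$ is constant on each class in $\Omega$. The pattern of $w$ can also be fixed independently of $r$ and of the colouring.
\end{theorem}

The case $s=1$ proves both conjectures. The case $\Omega=A^\ell$ gives a subspace, with blocks of a fixed size, on which the colour depends only on how often each letter is used.

\begin{theorem}\label{geom}
Let $X$ be a subtransitive set of circumradius $\rho$, let $p$ be a prime, and let $\varepsilon>0$. Then $X$ is congruent to a subset of a finite set of circumradius less than $\rho+\varepsilon$ on which a finite $p$-group of isometries acts transitively.
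\end{theorem}

In particular, the subtransitive sets are exactly the subsoluble sets. Theorem~\ref{geom} answers the questions of Behague and P\'alv\"olgyi stated above.

\begin{corollary}\label{sphere}
Let $X$ be subtransitive with circumradius $\rho$, and let $R>\rho$. For every $r$ there is an $n$ such that every $r$-colouring of the $n$-dimensional sphere of radius $R$ contains a monochromatic congruent copy of $X$.
\end{corollary}

The radius is sharp: $R=\rho$ fails for every transitive set with at least two points \cite{Pal}.

\subsection*{Method}

Our method has a parallel in the argument of Conlon and Kam\v cev \cite{CK} that, for odd $r$, monochromatic lines in an $r$-coloured $[3]^n$ may need $r$ wildcard intervals. They colour a word by contracting it and evaluating it in a group. The fixed stretches of a variable word then act as constants, and being monochromatic becomes a system of equations in the group, with one term for each wildcard interval. For lines, their system has no short solution.

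Our argument runs in the opposite direction. Section~\ref{sec:transfer} shows that there is a single group in which solving such equations gives monochromatic sets for \emph{every} finite colouring. Section~\ref{sec:poly} shows that the equations for a block set have a solution of bounded length in every group. Sections~\ref{sec:trees} and~\ref{sec:radius} prove the geometric results.

\section{Symmetric polynomials}\label{sec:poly}

A \emph{swap structure} is a set $M$ with a binary operation $*_c$ for each $c\in M$, such that
\begin{equation}\label{swap}
c*_c b=b*_c c\qquad\text{for all }b,c\in M.
\end{equation}
No associativity is assumed. Every group is a swap structure under $x*_cy=xc^{-1}y$.

A \emph{polynomial} is a formal expression built from variables $x_1,\dots,x_\ell$ and constants from $M$ using these operations. The subscripts $c$ are always constants. A polynomial is \emph{uniform of degree $d\ge1$} if each variable occurs exactly $d$ times, and its \emph{size} is then $\ell d$.

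\begin{lemma}\label{key}
Let $M$ be a swap structure and let $\Omega\subseteq M^\ell$ be a nonempty union of at most $s$ rearrangement classes. There is a uniform polynomial, of size at most $2^{(s\,\ell!)^{\ell-1}-1}$, whose value is constant on each class in $\Omega$.
\end{lemma}

\begin{proof}
We use induction on $\ell$, for all $s$ and $\Omega$ at once. For $\ell=1$ take $x_1$. Let $\ell\ge2$.

\emph{Merging two entries.} Fix $a\in\Omega$. Let $\Omega'\subseteq M^{\ell-1}$ consist of all tuples obtained by deleting one entry from a member of $\Omega$. It is a union of at most $s\ell$ classes. By induction there is a uniform polynomial $Q$ in $\ell-1$ variables, of degree $q$ say, that is constant on each of them. Put
\[
H(y)=Q(y,a_3,\dots,a_\ell),\qquad c=H(a_1),
\]
where $a_3,\dots,a_\ell$ are constants. Define $\Phi=(\Phi_1,\dots,\Phi_\ell)$ by
\begin{equation}\label{merge}
\Phi_i(x_1,\dots,x_\ell)=H(x_i)*_cQ(x_1,\dots,x_{i-1},x_{i+1},\dots,x_\ell).
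\end{equation}
The variable $x_i$ occurs $q$ times in the first factor, and each other variable occurs $q$ times in the second. So $\Phi_i$ is uniform, and by the inductive bound its size is
\begin{equation}\label{size}
\ell q\le 2(\ell-1)q\le 2^{(s\,\ell!)^{\ell-2}}.
\end{equation}

For $b\in\Omega$, the choice of $Q$ shows that $\Phi_i(b)$ is determined by the value $b_i$ and the multiset of entries of $b$. This gives the first two of the following properties.
\begin{enumerate}
\item[(i)] On $\Omega$, the map $\Phi$ commutes with permutations of the coordinates.
\item[(ii)] If $b\in\Omega$ and $b_i=b_j$, then $\Phi_i(b)=\Phi_j(b)$.
\item[(iii)] $\Phi_1(a)=\Phi_2(a)$.
\end{enumerate}
For (iii), note that $\Phi_1(a)=H(a_1)*_cH(a_2)$ and $\Phi_2(a)=H(a_2)*_cH(a_1)$. These are equal by \eqref{swap}.

\emph{Iteration.} By (i), $\Phi$ maps each class in $\Omega$ onto a class, so $\Phi(\Omega)$ is again a union of at most $s$ classes. By (ii), $\Phi$ does not increase the number of distinct entries of any tuple in $\Omega$. If $\Omega$ contains a nonconstant tuple, we can choose $a\in\Omega$ with $a_1\ne a_2$, and by (iii) this number then drops for the class of $a$. Otherwise choose $a$ arbitrarily.

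Repeat the construction with $\Phi(\Omega)$ in place of $\Omega$, choosing new $a$ and $Q$, and continue for $s(\ell-1)$ steps in all. The composite map $\Psi$ commutes with permutations on $\Omega$ and sends every member of $\Omega$ to a constant tuple. Hence its first coordinate $\Psi_1$ is constant on each class.

Substituting uniform polynomials of a common size into a uniform polynomial gives a uniform polynomial, and the sizes multiply. So $\Psi_1$ is uniform. By \eqref{size}, the base-two logarithm of its size is at most $s(\ell-1)(s\,\ell!)^{\ell-2}\le(s\,\ell!)^{\ell-1}-1$.
\end{proof}

For example, if $M$ has a single commutative operation, written as juxtaposition, one can take $Q(x,y)=xy$. Then \eqref{merge} sends $(a_1,a_2,a_3)$ to
\[
\big((a_1a_3)(a_2a_3),\ (a_2a_3)(a_1a_3),\ (a_3a_3)(a_1a_2)\big).
\]
Merging letters one pair at a time is familiar from Shelah \cite{Shelah} and K\v r\'\i\v z \cite{Kriz}. The point of \eqref{merge} is that it merges a pair while keeping the full $S_\ell$-symmetry, so no chain of normal subgroups is needed.

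\section{From groups to colourings}\label{sec:transfer}

Let $W$ be the semigroup of nonempty words over $A$. Let $\beta W$ be the set of ultrafilters on $W$, with each word identified with its principal ultrafilter. For $c\in\beta W$, write $\forall^cu\ \phi(u)$ to mean $\{u:\phi(u)\}\in c$. We use two standard facts \cite[Chapters 1, 2 and 4]{HS}; their use for variable words is also standard \cite{BBH}.
\begin{itemize}
\item The rule $B\in cc'\iff\forall^cu\ \forall^{c'}u'\ (uu'\in B)$ extends concatenation and makes $\beta W$ a compact Hausdorff right topological semigroup.
\item Every such semigroup $\Sigma$ contains an idempotent $e$ for which $e\Sigma e$ is a group with identity $e$. Any minimal idempotent will do.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{main}]
Fix such an idempotent $e\in\beta W$ and let $\Gamma=e(\beta W)e$. For $t\in A^\ell$ put $\bar t=(et_1e,\dots,et_\ell e)\in\Gamma^\ell$. The set $\{\bar t:t\in\Omega\}$ is a union of at most $s$ rearrangement classes. Lemma~\ref{key}, applied to the group $\Gamma$, gives a uniform polynomial $P$ that is constant on each of them. Its degree $d$ satisfies the stated bound. Multiplying out, and inserting $e$ where necessary, we can write
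\[
P=c_0x_{i_1}c_1x_{i_2}\cdots x_{i_L}c_L,\qquad c_j\in\Gamma,\quad L=\ell d.
\]
The degree $d$ and the pattern $x_{i_1}\cdots x_{i_L}$ have now been fixed, without reference to any colouring. Since $c_je=ec_j=c_j$, we have in $\beta W$
\begin{equation}\label{eval}
P(\bar t)=c_0t_{i_1}c_1t_{i_2}\cdots t_{i_L}c_L.
\end{equation}

Let $\chi$ be any finite colouring of $W$. For $t\in\Omega$, the ultrafilter $P(\bar t)$ contains exactly one colour class, say that of colour $\kappa(t)$. The function $\kappa$ is constant on each class in $\Omega$. By \eqref{eval},
\[
\forall^{c_0}u_0\ \forall^{c_1}u_1\cdots\forall^{c_L}u_L\qquad
\chi(u_0t_{i_1}u_1\cdots t_{i_L}u_L)=\kappa(t).
\]
Ultrafilter quantifiers commute with finite conjunctions, and $\Omega$ is finite. So there are words $u_0,\dots,u_L$ for which this equality holds for all $t\in\Omega$ at once. The variable word $w=u_0x_{i_1}u_1\cdots x_{i_L}u_L$ has the prescribed pattern and satisfies $\chi(w(t))=\kappa(t)$ on $\Omega$.

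Finally, fix $r$ and suppose that for every $n$ some $r$-colouring of $A^n$ admits no suitable word with this pattern. Together these colourings form an $r$-colouring of $W$. All the words $w(t)$ found above have the same length, so we have a contradiction. Thus some $n$ works. Every larger $n$ then works, by fixing the extra coordinates.
\end{proof}

We record three consequences. Parts (a) and (b) are the group and geometric forms of the conjecture in \cite{LRW}, now with parameters independent of $r$. For soluble groups they follow from \cite{Kriz,KK}. Part (c) says that additive weight colourings, simpler relatives of those in \cite{CK}, are the only obstruction to a colour-independent bound on the number of wildcard positions.

\begin{corollary}
\begin{enumerate}
\item[(a)] For every finite group $G$ there is an $L$ such that, for every $r$ and all large $n$, every $r$-colouring of $G^n$ admits $y\in G^n$ and an $L$-element set $I\subseteq[n]$ with the following property. The $|G|$ words obtained by multiplying all the entries $y_i$, $i\in I$, on the right by a common $h\in G$ have the same colour.
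\item[(b)] For every finite transitive set $X$ there is an $\alpha>0$ such that, for every $r$ and all large $n$, every $r$-colouring of $X^n$ contains a monochromatic congruent copy of $\alpha X$.
\item[(c)] For $t^1,\dots,t^k\in A^\ell$, the following are equivalent.
\begin{enumerate}
\item[(1)] There is an $L$ such that, for every $r$ and all large $n$, every $r$-colouring of $A^n$ admits an $\ell$-variable word $w$ with at most $L$ variable positions for which $w(t^1),\dots,w(t^k)$ have the same colour.
\item[(2)] There are positive integers $m_1,\dots,m_\ell$ such that, for each $a\in A$, the sum $\sum_{i:\,t^j_i=a}m_i$ does not depend on $j$.
\end{enumerate}
\end{enumerate}
\end{corollary}

\begin{proof}
(a) The tuples $(gh)_{g\in G}$, for $h\in G$, are rearrangements of one another. Apply Theorem~\ref{main} and take $L=d|G|$.

(b) Let $G$ be the group of distance-preserving permutations of $X$. The tuples $t(v)=(gv)_{g\in G}$, for $v\in X$, are rearrangements of one another. The map $v\mapsto w(t(v))$ multiplies all distances by $\sqrt{d|G|}$.

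(c) Given (2), repeat the $i$th entry of each $t^j$ exactly $m_i$ times. The resulting tuples are rearrangements of one another. Apply Theorem~\ref{main} and identify the variables that come from the same $i$.

Given (1), colour each word by its vector of letter counts modulo $L+1$, and let $m_i$ count the occurrences of $x_i$ in the resulting $w$. For each $a$, the $k$ sums in (2) lie in $[0,L]$ and are congruent modulo $L+1$, so they are equal.
\end{proof}

\section{Embedding in an orbit of a $p$-group}\label{sec:trees}

\begin{proposition}\label{ptree}
Let $a\in\R^\ell$, let $p$ be prime and let $\varepsilon>0$. The set of rearrangements of $a$ is congruent to a subset of the orbit, under a $p$-group of coordinate permutations, of a vector of norm at most $|a|+\varepsilon$.
\end{proposition}

\begin{proof}
A \emph{$p$-tree} is a finite rooted tree in which every non-leaf vertex has exactly $p$ children, arranged in a cyclic order. Isomorphisms preserve the root and the cyclic orders. The automorphism group of a $p$-tree is a $p$-group, by induction: it acts on the children of the root through a subgroup of $C_p$, and the kernel is the product of the automorphism groups of their subtrees.

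\emph{Step 1: a tree that forgets an ordering.}
Let $G=S_\ell$. Let $M$ be the set of isomorphism classes of $p$-trees with leaves labelled by elements of $G$. Define $u*_cv$ to be the tree whose root has the subtrees
\[
u,\ v,\ \underbrace{c,\dots,c}_{p-2}
\]
in this cyclic order. A rotation at the root gives \eqref{swap}, so $M$ is a swap structure.

Apply Lemma~\ref{key}, with variables $y_g$ for $g\in G$, to the rearrangements of the tuple of all $|G|$ one-vertex trees. Write the resulting polynomial out as a tree, and rename each constant leaf label $g$ as $z_g$. We obtain a $p$-tree $\tau(y;z)$ with leaves labelled by the symbols $y_g$ and $z_g$, in which each $y_g$ occurs exactly $d\ge1$ times. Let $N$ be its number of leaves and $N_0=N-d|G|<N$ its number of $z$-leaves.

For $G$-indexed tuples $u,v$ of labelled $p$-trees, with any label set, form $\tau(u;v)$ by replacing each leaf $y_g$ by $u_g$ and each leaf $z_g$ by $v_g$. Label-preserving isomorphisms survive such replacements. So the conclusion of Lemma~\ref{key} gives
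\begin{equation}\label{forget}
\tau(u;v)=\tau(v;v)\quad\text{whenever $u$ is a rearrangement of $v$.}
\end{equation}
Here and below, equality of labelled trees means isomorphism.

\emph{Step 2: making the constant leaves rare.}
For a $G$-indexed tuple $u$ and $h\in G$, define $u^h$ by $(u^h)_g=u_{hg}$. Then $(u^\sigma)^h=u^{\sigma h}$. Define tuples $u\star v$ and $F(u)$ by
\[
(u\star v)_h=\tau(u^h;v^h),\qquad F(u)=u\star u.
\]
From the definition and from \eqref{forget}, respectively,
\begin{equation}\label{equiv}
F(u^\sigma)=F(u)^\sigma,\qquad u^\sigma\star u=F(u)\qquad(\sigma\in G).
\end{equation}

We now build tuples of trees with labels in $\{x_1,\dots,x_\ell\}\cup[\ell]$. Let $U^{(0)}_g$ be a single leaf labelled $x_{g(1)}$, and let $C^{(0)}_g$ be a single leaf labelled by the constant $g(1)$. Put
\[
U^{(j+1)}=U^{(j)}\star U^{(j)},\qquad C^{(j+1)}=U^{(j)}\star C^{(j)}.
\]
Fix $\sigma\in G$ and substitute $\sigma(i)$ for each $x_i$. Then $U^{(0)}$ becomes $(C^{(0)})^\sigma$. By \eqref{equiv} and induction, $U^{(j)}$ becomes $F^j(C^{(0)})^\sigma$ and $C^{(j)}$ becomes $F^j(C^{(0)})$. The latter does not depend on $\sigma$.

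Every entry of $U^{(j)}$ or $C^{(j)}$ has $N^j$ leaves. Entries of $U^{(j)}$ have no constant leaves, and each entry of $C^{(j)}$ has $N_0^j$ of them.

The variables occur equally often in the whole tuple $U^{(j)}$. Indeed, this holds for $j=0$, and $U^{(j+1)}$ contains altogether $N$ copies of each entry of $U^{(j)}$. Each entry of $C^{(j+1)}$ is made from $d$ copies of every entry of $U^{(j)}$, together with $N_0$ entries of $C^{(j)}$. By induction, the variables occur equally often in each single entry of $C^{(j)}$.

\emph{Step 3: the embedding.}
Let $T$ be an entry of $C^{(j)}$, where $j\ge1$. Each variable occurs in $T$ exactly $m=(N^j-N_0^j)/\ell$ times. Map $b\in\R^\ell$ to the vector indexed by the leaves of $T$ that has entry $b_i/\sqrt m$ at each leaf labelled $x_i$, and entry $a_i/\sqrt m$ at each leaf labelled $i$. This map preserves distances.

By Step 2, the labellings of $T$ given by the substitutions $x_i\mapsto\sigma(i)$ are all isomorphic. So the images of the rearrangements of $a$ lie in one orbit of the automorphism group of the underlying $p$-tree. Their squared norm is at most
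\[
|a|^2\Big(1+\frac{\ell N_0^j}{N^j-N_0^j}\Big),
\]
which tends to $|a|^2$ as $j\to\infty$.
\end{proof}

\section{The optimal radius}\label{sec:radius}

A subset of a transitive set can have much smaller circumradius than the whole set. The next proposition deals with this.

\begin{proposition}\label{radius}
Let $X$ be subtransitive with circumradius $\rho$, and let $\varepsilon>0$. Then $X$ is congruent to a set of rearrangements of a single vector $a$ with $|a|\le\rho+\varepsilon$.
\end{proposition}

We need two tools. The first is Banach's theorem \cite{Banach} that there is a positive, translation-invariant linear functional $\int^*$ on \emph{all} bounded, compactly supported functions $\R\to\R$ that agrees with the usual integral on continuous ones. The second is a simple case of de Bruijn's difference property \cite{dB}, which we prove. Write $\Delta_gF(x)=F(x+g)-F(x)$.

\begin{lemma}\label{diff}
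Let $F:\R^n\to\R$ be locally bounded, and let $q\ge1$. If $\Delta_{g_1}\cdots\Delta_{g_q}F$ is continuous for every choice of $g_1,\dots,g_q$, then $F$ is continuous.
\end{lemma}

\begin{proof}
Differences of $F$ are locally bounded, so by induction it suffices to treat $q=1$. Let $\mathcal L$ be the set of limits of $F(y_j)-F(0)$ along sequences $y_j\to0$. It is bounded. Suppose $(y_j)$ gives the limit $\lambda$. Continuity of $\Delta_xF$ at $0$ shows that $F(x+y_j)-F(x)\to\lambda$ for every fixed $x$. Let $x$ run through a sequence giving $\lambda'\in\mathcal L$, and choose $j$ large enough for each $x$. This shows that $\lambda+\lambda'\in\mathcal L$. Being bounded and closed under addition, $\mathcal L$ equals $\{0\}$. So $F$ is continuous at $0$, and hence everywhere, since $F(x+y)=\Delta_xF(y)+F(y)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{radius}]
We may assume that $X=\{v_1,\dots,v_k\}$ with $k\ge2$, that $X$ affinely spans $\R^D$, and that $|v_i|=\rho$ for all $i$. Identify the affine function $f(x)=\langle\xi_f,x\rangle+f(0)$ with the point $(\xi_f,f(0))\in\R^{D+1}$, and write $\|f\|$ for its norm.

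A \emph{weighting} is a finitely supported nonnegative measure $\mu$ on the affine functions. It is \emph{balanced} if its image under $f\mapsto f(v_i)$ is the same for every $i$. It is \emph{admissible} if it is balanced and $\sum_f\mu(f)\xi_f\xi_f^{\mathsf T}=I$. Put
\[
\cost(\mu)=\sum_f\mu(f)f(0)^2,\qquad
\gamma=\inf\{\cost(\mu):\mu\text{ admissible}\}.
\]

\emph{Step 1: it suffices to show that $\gamma=0$.}
Let $\mu$ be admissible with cost at most $\varepsilon^2$. The balanced weightings supported in the support of $\mu$ form a rational polyhedral cone. So $\mu=\sum_j\alpha_j\mu_j$, where $\alpha_j>0$ and each $\mu_j$ is balanced and integer-valued. For every $j$ and $f$, list the function $\sqrt{\alpha_j}f$ exactly $\mu_j(f)$ times. The listed functions are the coordinates of a distance-preserving affine map $\Theta$ with $|\Theta(0)|\le\varepsilon$. The vectors $\Theta(v_i)$ are rearrangements of one another and have norm at most $\rho+\varepsilon$, as required.

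\emph{Step 2: completing a single function.}
Let $\mathcal E$ be the product of the space of symmetric $D\times D$ matrices with $k-1$ copies of the space of finitely supported signed measures on $\R$. Define elements of $\mathcal E$ by
\[
z(f)=\Big(\xi_f\xi_f^{\mathsf T},\ \big(\delta_{f(v_i)}-\delta_{f(v_1)}\big)_{i=2}^k\Big),\qquad
z(\mu)=\sum_f\mu(f)z(f),\qquad \mathbf e=(I,0).
\]
Thus $\mu$ is admissible exactly when $z(\mu)=\mathbf e$. We claim that there are constants $K,K_0>0$ such that every $f$ has a weighting $\mu_f$ with
\begin{equation}\label{complete}
z(f)+z(\mu_f)=K_0|\xi_f|^2\mathbf e,\qquad \cost(\mu_f)\le K\|f\|^2.
\end{equation}

Since $X$ is subtransitive, there are a finite group $G\le O(m)$ and a map $\iota(x)=Jx+o$ from $\R^D$ to $\R^m$, with $J^{\mathsf T}J=I$, that sends $X$ into one $G$-orbit. If $\xi_f=0$, take $\mu_f=0$. Otherwise extend $b_1=J\xi_f$ to an orthogonal basis $b_1,\dots,b_m$ of vectors of length $|\xi_f|$, and put
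\[
f_{j,g}(x)=\langle b_j,g\iota(x)\rangle+f(0)-\langle b_1,o\rangle\qquad(j\in[m],\ g\in G).
\]
Then $f_{1,\mathrm{id}}=f$. With unit weights this family is balanced, because $g\iota(v_i)$ runs uniformly through the same orbit for every $i$. Its gradients $J^{\mathsf T}g^{\mathsf T}b_j$ have outer squares summing to $|G||\xi_f|^2I$. Also $|f_{j,g}(0)|\le2|o||\xi_f|+|f(0)|$. So the family with the member $f_{1,\mathrm{id}}$ removed gives $\mu_f$, with $K_0=|G|$.

In particular, admissible weightings exist, and $0\le\gamma<\infty$.

\emph{Step 3: duality.}
For $y$ in the linear span of the vectors $z(f)$, define
\[
\pi(y)=\inf\{\cost(\mu)-t\gamma:\ \mu\text{ a weighting},\ t\in\R,\ z(\mu)=y+t\mathbf e\}.
\]
By \eqref{complete}, this is an infimum over a nonempty set. If $z(\mu)=t\mathbf e$, then $t\ge0$ and $\cost(\mu)\ge t\gamma$. Hence $\pi(0)=0$. Adding representations of $y$ and $-y$ now shows that $\pi(y)>-\infty$. So $\pi$ is a real-valued sublinear functional.

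By the Hahn--Banach theorem there is a linear functional $\Lambda\le\pi$. Extend it linearly to $\mathcal E$. We have $\pi(-\mathbf e)\le-\gamma$, $\pi(z(f))\le f(0)^2$ and $\pi(-z(f))\le K\|f\|^2$. Therefore
\[
\Lambda(\mathbf e)\ge\gamma,\qquad -K\|f\|^2\le\Lambda(z(f))\le f(0)^2.
\]
By the definition of $z(f)$, there are a symmetric matrix $B$ and functions $u_i:\R\to\R$ with $\sum_iu_i=0$ such that
\[
\Lambda(z(f))=\xi_f^{\mathsf T}B\xi_f+U(f),\qquad U(f)=\sum_{i=1}^ku_i(f(v_i)),
\]
and $\Lambda(\mathbf e)=\operatorname{tr}B$. Thus $\operatorname{tr}B\ge\gamma$ and $|U(f)|=O(\|f\|^2)$. Since $\sum_iu_i=0$, we also have $\sum_f\mu(f)U(f)=0$ for every balanced $\mu$. The functions $u_i$ need not be measurable or locally bounded, which is the reason for the next step.

\emph{Step 4: smoothing.}
Fix $\eta>0$ and a continuous probability density $\varphi$ supported in $[-\eta,\eta]$. Put
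\[
V(f)=\int^*U(f+t)\varphi(t)\,dt.
\]
Then $|V(f)|=O(1+\|f\|^2)$. Adding the same constant to all functions preserves balance. So linearity and positivity of $\int^*$ give
\begin{align}
\sum_f\mu(f)V(f)&=0&&\text{for every balanced }\mu,\label{ann}\\
\xi^{\mathsf T}B\xi+V(\xi,0)&\le\eta^2&&\text{for every }\xi\in\R^D.\label{upper}
\end{align}

We show that $V$ is continuous. Fix $i$ and real numbers $h_j$ for $j\ne i$. Choose affine functions $g_j$ with $g_j(v_j)=0$ and $g_j(v_i)=h_j$. The operator $\prod_{j\ne i}\Delta_{g_j}$ kills every term of $U$ except the $i$th. Evaluating at the constant function $t$ gives
\[
\Big(\prod_{j\ne i}\Delta_{h_j}\Big)u_i(t)=\Big(\prod_{j\ne i}\Delta_{g_j}\Big)U(0,t).
\]
Hence every $(k-1)$-fold difference of $u_i$ is locally bounded.

It follows that any $(k-1)$-fold difference of $U$ has the form $\sum_i\tilde u_i(f(v_i))$, with each $\tilde u_i$ locally bounded. By translation invariance, the corresponding difference of $V$ is
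\[
\sum_i\int^*\tilde u_i(t)\,\varphi\big(t-f(v_i)\big)\,dt.
\]
This is continuous in $f$, since $\varphi$ is uniformly continuous with compact support and $\int^*$ is positive. By Lemma~\ref{diff}, $V$ is continuous.

\emph{Step 5: Gaussian averaging.}
Take an admissible $\mu$ of total mass $\omega$. Let $Z=\pm\sqrt\omega f$, where $f$ has law $\mu/\omega$ and the sign is uniform and independent of $f$. Then $Z$ has mean zero and a balanced law, and $\E\,\xi_Z\xi_Z^{\mathsf T}=I$. By balance,
\[
\E Z(v_i)^2=\rho^2+2\big\langle v_i,\E[Z(0)\xi_Z]\big\rangle+\E Z(0)^2
\]
does not depend on $i$. As $X$ affinely spans $\R^D$, this forces $\E[Z(0)\xi_Z]=0$.

Let $Z_n$ be the sum of $n$ independent copies of $Z$, divided by $\sqrt n$. For every $t\in\R$ the law of $Z_n+t$ is balanced, so $\E V(Z_n+t)=0$ by \eqref{ann}. By the central limit theorem, $Z_n$ converges in distribution to $(\xi,\zeta)$. Here $\xi$ is a standard Gaussian vector in $\R^D$, and $\zeta$ is an independent centred Gaussian, possibly zero. The fourth moments of $Z_n$ are bounded, and $V$ is continuous with at most quadratic growth. We may therefore pass to the limit:
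\[
\E\,\psi(t+\zeta)=0\quad\text{for all }t,\qquad\text{where }\psi(t)=\E V(\xi,t).
\]
The function $\psi$ is continuous with at most quadratic growth, so it is a tempered distribution. Its Fourier transform vanishes after multiplication by the characteristic function of $\zeta$, which is smooth and nowhere zero. Hence $\psi=0$.

Averaging \eqref{upper} over the Gaussian vector $\xi$ now gives
\[
\gamma\le\operatorname{tr}B=\E\,\xi^{\mathsf T}B\xi+\psi(0)\le\eta^2.
\]
Since $\eta>0$ was arbitrary, $\gamma=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{geom}]
Apply Proposition~\ref{radius} and then Proposition~\ref{ptree}, each with $\varepsilon/3$. The resulting orbit contains a copy of $X$ and lies on a sphere of radius less than $\rho+\varepsilon$. Its circumradius is at most the radius of that sphere.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{sphere}]
P\'alv\"olgyi \cite[Theorem 2]{Pal} proved the following. Suppose a soluble group of isometries acts transitively on a finite set $Y$, and $R$ exceeds the circumradius of $Y$. Then for every $r$ there is an $n$ such that every $r$-colouring of the $n$-dimensional sphere of radius $R$ contains a monochromatic congruent copy of $Y$.

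Finite $p$-groups are soluble, so Theorem~\ref{geom} with $\varepsilon=R-\rho$ supplies such a $Y$ containing a copy of $X$.
\end{proof}

\end{document}
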